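# Singular multiple integrals in the plane: no cavitation and no singular set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that planar local minimizers of the Lebesgue–Serrin–Marcellini extension of $\int[|Dw|^p+\sqrt{1+(\det Dw)^2}-f\cdot w]\,dx$ do not cavitate for any $p\in(1,2)$, under a sharp potential theoretic condition on $f$, and that their gradient is continuous everywhere when $p\ge 8/7$.

## 1. Introduction

We establish everywhere regularity for relaxed minimizers of polyconvex integrals of the form
$$
W^{1,p}(\Omega,\mathbb R^2)\ni w\mapsto\mathcal F(w;\Omega):=\int_\Omega\big[\Phi(Dw)+h(\det Dw)-f\cdot w\big]\,dx. \tag{1.1}
$$
Here $\Omega\subset\mathbb R^2$ is open and bounded. We take $\Phi(\xi):=|\xi|^p$ in the singular range $1<p<2$, which is our main concern, and $\Phi(\xi):=(1+|\xi|^2)^{p/2}-1$ if $p\ge2$. The function $h\in C^\infty(\mathbb R)$ satisfies
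$$
h\ge0,\qquad 0\le h''(t)\le L(1+|t|)^{\kappa-2},\qquad 1/2<\kappa<p/2. \tag{1.2}
$$
The integrand has $(p,q)$-growth with $q:=\max\{2,p\}$. The Lebesgue–Serrin–Marcellini extension of (1.1) is
$$
\bar{\mathcal F}(w;\Omega):=\inf\Big\{\liminf_{j\to\infty}\mathcal F(w_j;\Omega):\ w_j\in W^{1,q}_{\rm loc}(\Omega,\mathbb R^2),\ w_j\rightharpoonup w\text{ in }W^{1,p}(\Omega,\mathbb R^2)\Big\}. \tag{1.3}
$$
The guiding example is
$$
\mathcal H(w;\Omega):=\int_\Omega\Big[|Dw|^p+\sqrt{1+(\det Dw)^2}-f\cdot w\Big]dx,\qquad 1<p<2. \tag{1.4}
$$

Functionals of this kind arise in the theory of cavitation in compressible elasticity [2]. For $p<2$, maps that open a hole have finite energy, and (1.4) is not $W^{1,p}$-quasiconvex [3]. Marcellini [23, 24] proposed the extension (1.3) to assign an energy to such deformations. It is still finite on radial cavities, but it acquires a singular part which charges their volume; see [6, 14] for its representation as a measure. Two questions follow. Do minimizers of (1.3) actually cavitate? Do they have singular points at all?

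The available theory gives regularity almost everywhere. After Evans [13] and Acerbi & Fusco [1], partial regularity for relaxed minimizers was proved by Schmidt [27], and by Gmeineder & Kristensen [18] in the range $q<\min\{np/(n-1),p+1\}$. De Filippis [9] and De Filippis & Stroffolini [11] obtained sharp criteria in terms of potentials of $f$, in the spirit of Kuusi & Mingione [22]. In the plane, [11] covers (1.4) for $8/5<p<2$: if $f\in L(2,1)$, then $Du$ is continuous outside a closed null set. These results do not exclude cavities, which sit in the exceptional set.

Under standard growth, the singular set has dimension less than $n$, by a recent theorem of De Filippis, Kristensen, Mingione & Strong [10]. It need not be empty, even in the plane: Guerra & Tione [20] found a singular minimizer $\mathbb R^2\to\mathbb R^6$ of a smooth strongly polyconvex functional. Moreover, weak solutions of polyconvex Euler–Lagrange systems can be nowhere $C^1$ [28], see also [26].

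The positive results closest to ours concern energies that control $W^{1,2}$. For $|Dw|^2+h(\det Dw)$, Bauman, Owen & Phillips [4] found maximum principles and a priori estimates for solutions assumed to be smooth. Fusco & Hutchinson [16] proved partial regularity and everywhere continuity for a planar model problem of this type. Guerra & Tione [19] showed that stationary points of conformally invariant, frame indifferent polyconvex energies are smooth outside a discrete set. To our knowledge, not even continuity was known for relaxed minimizers of (1.4). The integrand in (1.4) is not convex near infinity, so the asymptotic theory of [7] does not apply.

We use the notion of minimizer from [11, 27]. We extend $f$ by zero outside $\Omega$, and always assume that $f\in L^m$, where $m\ge 2p/(3p-2)$ if $p<2$, and $m=2$ otherwise.

**Definition 1.** A map $u\in W^{1,p}(\Omega,\mathbb R^2)$ is a local minimizer of (1.3) if every point of $\Omega$ has a Lipschitz neighborhood $U\Subset\Omega$ such that $\bar{\mathcal F}(u;U)<\infty$ and $\bar{\mathcal F}(u;U)\le\bar{\mathcal F}(w;U)$ for all $w\in W^{1,p}(U,\mathbb R^2)$ with $\operatorname{supp}(u-w)\Subset U$.

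Our main result says that the singular set is empty.

**Theorem 1.** *Assume (1.2), and let $u$ be a local minimizer of (1.3). Suppose that $p\ge8/7$, or that $p>1$ and $L\le L_0(p,\kappa)$, where $L_0>0$ is defined in Section 3.3. If*
$$
\int_\Omega|f|^2\log^\alpha(e+|f|)\,dx<\infty\qquad\text{for some }\alpha>2, \tag{1.5}
$$
*then $Du$ is continuous in the whole of $\Omega$. If $f\in L^{d}$ for some $d>2$, then $Du$ is locally Hölder continuous. In either case $u$ solves the Euler–Lagrange system of (1.1), and $\bar{\mathcal F}(u;U)=\mathcal F(u;U)$ for every ball $U\Subset\Omega$.*

Condition (1.5) is the one that appears in two dimensions in the theory of convex, nonuniformly elliptic integrals [5]. Cavitation can be excluded in the full singular range, and for much rougher data. Consider the Wolff type potential
$$
\mathbf W^f_m(x,\varrho):=\int_0^\varrho\Big(y^{pm}\fint_{B_y(x)}|f|^m\Big)^{\frac1{m(p-1)}}\frac{dy}{y}.
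$$

**Theorem 2.** *Assume (1.2) with $1<p<2$, and let $u$ be a local minimizer of (1.3). If $\mathbf W^f_m(x,\varrho)\to0$ as $\varrho\to0$, locally uniformly in $x$, then $u$ is continuous in the whole of $\Omega$. This applies in particular if $f\in L(2/p,1/(p-1))$. If $f\in L^2$, then $u\in C^{0,\beta}_{\rm loc}(\Omega,\mathbb R^2)$ for every $\beta<1$.*

The criterion has the same form as for the scalar $p$-Laplacian [21], and the Lorentz space is optimal. Indeed, if $v$ minimizes $\int[|Dv|^p-f^1v]$, then $(v,0)$ is a relaxed minimizer of (1.4) with $f=(f^1,0)$. For nonnegative, radially decreasing $f^1$, the radial solution is bounded exactly when $f^1\in L(2/p,1/(p-1))$.

The proofs have three ingredients.

* The first is a null Lagrangian of second order, built from the rotation angle of $Du$. It is coercive along smooth solutions however large $h'$ and $h''$ are (Section 3), and it leads to a priori estimates (Section 4). The weight $Z$ used there is, for $p=2$, essentially the function for which [4] proves a maximum principle. We use no maximum principle.
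* A priori estimates do not by themselves apply to minimizers of nonconvex problems. We bridge this gap by a continuity method, which shows that minimizers of suitable approximating functionals are smooth (Section 5).
* For Theorem 2, we transfer energy estimates from one functional to another by perturbing the coefficient of $|Dw|^p$ (Section 6.2).

We do not reach the endpoint $f\in L(2,1)$ in Theorem 1, and we do not know whether $Du$ is continuous when $p<8/7$ and $L$ is large. The arguments are two-dimensional.

## 2. Preliminaries

### 2.1. Notation

Unless stated otherwise, $c\ge1$ and the constants in $\lesssim$, $\approx$, $O(\cdot)$ depend only on $(p,\kappa,L)$. The letter $K$ denotes exponents with the same dependence, which may grow from line to line. For $\xi\in\mathbb R^{2\times2}$ we set
$$N:=|\xi|^2,\qquad d:=\det\xi,\qquad H:=1+|\xi|.$$
For $s>1$ and $\varsigma\in[0,1]$, let $V_{\varsigma,s}(\xi):=(\varsigma+|\xi|^2)^{(s-2)/4}\xi$. We recall from [17] that
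$$
\int_0^1\big(\varsigma+|\xi_0+y(\xi-\xi_0)|^2\big)^{\frac{s-2}2}dy\approx\big(\varsigma+|\xi|^2+|\xi_0|^2\big)^{\frac{s-2}2}\approx\frac{|V_{\varsigma,s}(\xi)-V_{\varsigma,s}(\xi_0)|^2}{|\xi-\xi_0|^2}. \tag{2.1}
$$

### 2.2. Approximating integrands

We regard a radial function $\phi(\xi)$ as a function of $N/2$, and a prime denotes differentiation in that variable. We associate with $\phi$ the quantities
$$
a:=\phi',\qquad g:=Na-\phi,\qquad b:=2g/N .
$$
They depend linearly on $\phi$. The eigenvalues of $D^2\phi$ are $a$ and $g'=a+Na'$.

Put $r:=p+4$ and let $\varsigma,\varepsilon\in(0,1]$, with $\varsigma=1$ if $p\ge2$. From now on,
$$
\phi:=\phi_1+\varepsilon\phi_2,\qquad \phi_2:=(1+N)^{r/2}-1 .
$$
If $p\ge2$, we take $\phi_1:=\Phi$. If $p<2$, we take
$$
\phi_1(\xi):=|\xi|\int_0^{|\xi|}\frac{g_1(y)}{y^2}\,dy,\qquad g_1(y):=(p-1)\big[(\varsigma+y^2)^{p/2}-\varsigma^{p/2}\big].
$$
This function is smooth, its associated $g$ is $g_1(|\xi|)$, and
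$$
0\le|\xi|^p-\phi_1(\xi)\le c\,\varsigma^{(p-1)/2}|\xi|. \tag{2.2}
$$
Since $pg_1\le y\,dg_1/dy\le2g_1$, we have $g_1\le\phi_1\le g_1/(p-1)$. Using $Na=g+\phi$ we find
$$
\begin{aligned}
&p-1\le g'/a\le1,&&2-2/p\le b/a\le1&&\text{for }\phi_1,\text{ if }p<2,\\
&1\le g'/a\le s-1,&&1\le b/a\le2-2/s&&\text{for }(1+N)^{s/2}-1,\text{ if }s\ge2.
\end{aligned} \tag{2.3}
$$
Each summand also satisfies $b\le 2g'$. Hence, uniformly in $\varsigma$ and $\varepsilon$, the function $\phi$ satisfies
$$
g'\approx b\approx a\approx(\varsigma+N)^{\frac{p-2}2}+\varepsilon(1+N)^{\frac{r-2}2},\qquad N|a'|\lesssim a,\qquad g\approx\phi\approx Na,\qquad b\le2\min\{a,g'\}. \tag{2.4}
$$

Finally, let
$$\psi(t):=\int_0^tyh''(y)\,dy=th'(t)-h(t)+h(0),\qquad Z:=1+g+\psi(d).$$
Since $0\le\psi(t)\lesssim t^2(1+|t|)^{\kappa-2}$, with $p_*:=\min\{p,2\}$ we have
$$
H^p\lesssim Z\approx1+\phi,\qquad \frac{\psi(d)^2}{a|d|}\lesssim H^{4\kappa-2p}Z,\qquad aZ\gtrsim Z^{2-2/p_*}. \tag{2.5}
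$$

### 2.3. On the Lebesgue–Serrin–Marcellini extension

We need only the following consequence of Definition 1.

**Lemma 2.1.** *Let $u$ and $U$ be as in Definition 1. There are smooth maps $u_j\rightharpoonup u$ in $W^{1,p}(U,\mathbb R^2)$, with $\mathcal F(u_j;U)$ bounded, such that for every ball $B\Subset U$ and all $v_j\in u_j+W^{1,q}_0(B,\mathbb R^2)$,*
$$
\liminf_{j\to\infty}\big[\mathcal F(v_j;B)-\mathcal F(u_j;B)\big]\ge0 .
$$

*Proof.* A diagonal argument gives $u_j\rightharpoonup u$ with $\mathcal F(u_j;U)\to\bar{\mathcal F}(u;U)$. Since the integrand has $q$-growth, a locally finite mollification allows us to take $u_j$ smooth.

Extend $v_j$ by $u_j$ outside $B$. If the lower limit is finite or $-\infty$, then along a subsequence realizing it, coercivity gives $v_j\rightharpoonup v$ in $W^{1,p}(U)$, with $v=u$ outside $B$. Therefore $\liminf\mathcal F(v_j;U)\ge\bar{\mathcal F}(v;U)\ge\bar{\mathcal F}(u;U)$. ∎

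## 3. Caccioppoli inequality

In this section and the next, $u$ is a smooth solution of
$$
-\operatorname{div}\big(a\,Du+h'(d)\operatorname{cof}Du\big)=f. \tag{3.1}
$$
All functions of $\xi$ are evaluated at $Du$, and $k:=h''(d)$. No constant depends on $\varsigma$ or $\varepsilon$.

### 3.1. Two null Lagrangians

If $\det\xi>0$, let $\theta(\xi):=\arg\big(\xi_{11}+\xi_{22}+i(\xi_{21}-\xi_{12})\big)$ be the rotation angle of $\xi$. If $\det\xi<0$, let $\theta(\xi)$ be the angle of the matrix obtained by changing the sign of the second row. The differential $D\theta$ is single valued, and $|\xi||D\theta|+N|D^2\theta|\lesssim1$.

With $\nabla^\perp:=(\partial_2,-\partial_1)$, define
$$
Y:=\nabla\frac N2-Du^T\Delta u=\sum_{i}\big(\partial_2u^i\,\nabla^\perp\partial_1u^i-\partial_1u^i\,\nabla^\perp\partial_2u^i\big),\qquad J:=\nabla^\perp\theta(Du),
$$
and
$$
\mathcal U:=\frac gN\,Y+\psi J,\qquad \mathcal V:=\mathcal U+(a-b)|d|\,J. \tag{3.2}
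$$
The coefficients of $J$ vanish on $\{d=0\}$. It follows that both $\mathcal U$ and $\mathcal V$ have the form
$$
\sum_{i,j}E_{ij}(Du)\,\nabla^\perp\partial_ju^i,\qquad\text{with }E\text{ locally Lipschitz and }|DE|\lesssim H^Ka. \tag{3.3}
$$
In particular they are locally Lipschitz, and their divergences are quadratic forms in $D^2u$.

Almost everywhere on $\{Du=0\}$ we have $D^2u=0$, so there is nothing to compute there. At any other point we can arrange that
$$Du=\operatorname{diag}(\lambda_1,\lambda_2),\qquad\lambda_1,\lambda_2\ge0.$$
To do so, we rotate both planes and, if $d<0$, reflect the target, which replaces $h(t)$ by $h(-t)$.

The second derivatives of $u$ then split into two *blocks*. For $\{i,j\}=\{1,2\}$, the $i$-th block consists of
$$
P:=\partial_{ii}u^i,\qquad Q:=\partial_{jj}u^i,\qquad R:=\partial_{ij}u^j .
$$
Within it we write $\lambda:=\lambda_i$, $\mu:=\lambda_j$, $s:=\lambda+\mu$, and
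$$
X:=\partial_i\frac N2=\lambda P+\mu R,\qquad d_i:=\partial_id=\mu P+\lambda R,\qquad M:=\lambda R-\mu P,\qquad S:=\mu R+\lambda Q .
$$
Then $Y_i=\mu R-\lambda Q$ and $J_i=(R-Q)/s$. The $i$-th equation in (3.1) reads
$$
a(P+Q)+a'\lambda X+k\mu d_i=-f^i. \tag{3.4}
$$
The quantity that we shall control is
$$
\mathcal G:=\frac{|f|^2}a+\sum_{\rm blocks}\Big(a\mathcal K+\frac{k\mu d_i^2}s\Big),\qquad \mathcal K:=R^2+\frac{\mu P^2+\lambda Q^2}s .
$$

**Lemma 3.1.** *Almost everywhere, $\operatorname{div}\mathcal U$ is the sum over the two blocks of*
$$
\frac{g'XY_i+bM(\lambda R+\mu Q)}N+\frac{k\lambda\mu\,d_i(R-Q)}s, \tag{3.5}
$$
*and this expression equals*
$$
a\mathcal K+\frac{a'\mu X\big(X+\lambda(R-Q)\big)}s+(b-a)\frac{M(\lambda R+\mu Q)}N+\frac{k\mu d_i^2+f^i(\mu P+\lambda Q)}s . \tag{3.6}
$$
*Likewise, $\operatorname{div}\mathcal V$ is the sum over the two blocks of*
$$
a\mathcal K+\frac{a'\mu X^2}s+(b-a)\frac{MS}N+\frac{k\mu d_i^2+f^i(\mu P+\lambda Q)}s . \tag{3.7}
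$$
*Moreover,*
$$
\partial_iZ=g'X+k\lambda\mu d_i=aY_i+a'\mu^2X-\lambda f^i. \tag{3.8}
$$

*Proof.* We have $\operatorname{div}J=0$, and
$$\operatorname{div}Y=|D^2u|^2-|\Delta u|^2=2\sum_{\rm blocks}(R^2-PQ).$$
Expanding the products shows that
$$
N(R^2-PQ)=XY_i+M(\lambda R+\mu Q). \tag{3.9}
$$
Hence $\operatorname{div}(Y/N)=2N^{-2}\sum M(\lambda R+\mu Q)$. Together with $\partial_i\psi=k\lambda\mu d_i$, this gives (3.5).

Next, $\lambda(R-Q)=d_i-(\mu P+\lambda Q)$. By (3.4), the last term in (3.5) therefore equals
$$
\frac{k\mu d_i^2}s+\big(a(P+Q)+a'\lambda X+f^i\big)\frac{\mu P+\lambda Q}s .
$$
Write $g'=a+Na'$ and $b=a+(b-a)$. Then (3.6) follows from (3.9) and the identities
$$
R^2-PQ+\frac{(P+Q)(\mu P+\lambda Q)}s=\mathcal K,\qquad Y_i+\frac{\lambda(\mu P+\lambda Q)}s=\frac{\mu\big(X+\lambda(R-Q)\big)}s .
$$

For (3.7), observe that
$$(a-b)'=-a'-\frac{2(a-b)}N,\qquad Nd_i-2\lambda\mu X=(\lambda^2-\mu^2)M.$$
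Consequently
$$
\partial_i\big((a-b)d\big)J_i=-\frac{a'\lambda\mu X(R-Q)}s+(a-b)\frac{(\lambda-\mu)M(R-Q)}N .
$$
Add this to (3.6) and use $\lambda R+\mu Q-(\lambda-\mu)(R-Q)=S$.

Finally, (3.8) follows from (3.4) and $Y_i=X-\lambda(P+Q)$. ∎

Directly from the definitions,
$$Y_i^2\le4N\mathcal K,\qquad\lambda\mu J_i^2\le2\mathcal K,\qquad\mu X^2\le sN\mathcal K,\qquad|\mu P+\lambda Q|\le s\sqrt{\mathcal K}.$$
With (2.4), (2.5) and (3.8), these give
$$
|\nabla Z|^2+|\mathcal U|^2+|\mathcal V|^2\lesssim Z\mathcal G,\qquad|\psi J|^2\lesssim H^{4\kappa-2p}Z\mathcal G. \tag{3.10}
$$

If $\lambda\ge\mu$, then $\mathcal K$ controls $Q^2+R^2$, and (3.4) can be solved for $P$, whose coefficient is at least $\min\{a,g'\}$. If $\lambda\le\mu$, then $\mathcal K$ controls $P^2+R^2$, and (3.4) can be solved for $Q$. Thus
$$
a|D^2u|^2\lesssim(1+kN/a)^2\,\mathcal G,\qquad\text{and in particular}\qquad a|D^2u|^2\lesssim H^K\mathcal G. \tag{3.11}
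$$

### 3.2. Coercivity

The point of (3.7) is that $h'$ does not appear, while $h''$ appears only with a good sign.

**Lemma 3.2.** *If $p\ge8/7$, then $\operatorname{div}\mathcal V\ge c^{-1}\mathcal G-c|f|^2/a$.*

*Proof.* By Young's inequality, it suffices to bound the first three terms of (3.7) from below by $c^{-1}a\mathcal K$. These terms are linear in $\phi$, so we may treat $\phi_1$ and $\phi_2$ separately.

Put $e:=g'/a$, $\bar e:=\min\{e,1\}$ and $T:=\lambda R-\mu Q$. Since $X^2+M^2=N(P^2+R^2)$ and $S^2+T^2=N(Q^2+R^2)$, the three terms add up to
$$
\frac a{sN}\Big[\mathcal P+\Big(\frac ba-1\Big)sMS\Big],\qquad\text{where}\quad \mathcal P:=\lambda(S^2+T^2)+\mu(eX^2+M^2)\ge\bar e\,sN\mathcal K .
$$
Now $\lambda T-\mu X=\lambda M-\mu S$. By the Cauchy–Schwarz inequality, $s(\lambda T^2+\mu X^2)\ge(\lambda M-\mu S)^2$. Hence
$$
s\mathcal P\ge(\lambda S-\mu M)^2+\lambda\mu(S+M)^2+\bar e\,(\lambda M-\mu S)^2 .
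$$
On the other hand,
$$
s^2MS=(\lambda S-\mu M)(\lambda M-\mu S)+\lambda\mu(S+M)^2 .
$$
Comparing the two displays gives $\mathcal P\ge\min\{1,2\sqrt{\bar e}\}\,s|MS|$.

It remains to see that $|b/a-1|$ stays below $\min\{1,2\sqrt{\bar e}\}$ by a fixed margin. In the first line of (2.3), $\bar e\ge1/7$ and $|b/a-1|\le3/4<2/\sqrt7$. In the second line, $\bar e=1$ and $|b/a-1|\le1-2/r$. ∎

The simpler field $\mathcal U$ is coercive for every $p>1$ in two regimes, and there it tolerates weights. Define
$$
\sigma:=\min\Big\{\frac{\min\{\lambda_1,\lambda_2\}}{\max\{\lambda_1,\lambda_2\}},\ \frac{kN}a\Big\}.
$$

**Lemma 3.3.** *There are $\sigma_0>0$ and $c$, depending only on $p$, such that almost everywhere on $\{\sigma\le\sigma_0\}$,*
$$
\operatorname{div}\mathcal U\ge c^{-1}\mathcal G-c|f|^2/a,\qquad \nabla Z\cdot Y\ge-cN\Big(\sqrt\sigma\,\mathcal G+|f|\sqrt{\mathcal G/a}\Big). \tag{3.12}
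$$

*Proof.* *Case 1: $\sigma$ is the ratio of the singular values.* Write $\simeq$ for equality up to $O\big(\sqrt\sigma\,\mathcal G+|f|\sqrt{\mathcal G/a}\big)$.

In the block where $\mu=\sigma\lambda$, we have $\mathcal K\approx\sigma P^2+Q^2+R^2$. Hence
$$
(3.6)\simeq g'\frac\mu sP^2+aQ^2+bR^2+\frac{k\mu d_i^2}s .
$$
By (3.8), $\partial_iZ=aY_i+O(a\sqrt{\sigma N\mathcal K})-\lambda f^i$.

In the block where $\lambda=\sigma\mu$, we have $\mathcal K\approx P^2+\sigma Q^2+R^2$ and $M=2\lambda R-d_i$. Using (3.4) to eliminate $Q$,
$$
\frac{aM(\lambda R+\mu Q)}N\simeq-\frac{a\mu d_iQ}N=\frac{\mu d_i}N\big(aP+a'\lambda X+k\mu d_i+f^i\big)\simeq aP^2+kd_i^2 .
$$
Hence
$$
(3.6)\simeq b\Big(P^2+\frac ka\,d_i^2\Big)+a\frac\lambda sQ^2+g'R^2 .
$$
In this block $X-Y_i=\lambda(P+Q)=O(\sqrt{\sigma N\mathcal K})$. Thus (3.8) gives
$$\partial_iZ=(a+a'\mu^2)Y_i+O(a\sqrt{\sigma N\mathcal K})-\lambda f^i,$$
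where $a+a'\mu^2\ge\min\{a,g'\}>0$.

For small $\sigma_0$, both inequalities in (3.12) now follow from (2.4).

*Case 2: $\sigma=kN/a$.* By (3.11), $\mathcal G\approx a|D^2u|^2+|f|^2/a$. The last term of (3.5) is $O(\sigma)\mathcal G$. By (3.4),
$$P+Q=-\frac{a'\lambda X}a+\mathcal R,\qquad\text{with }|\mathcal R|\lesssim\sigma|D^2u|+|f|/a.$$
Put $e:=g'/a$ and $y:=1+a'\lambda^2/a$, so that $y$ lies between $1$ and $e$. Then
$$Y_i=yX-\lambda\mathcal R,\qquad\lambda R+\mu Q=M-\frac{a'\lambda\mu}aX+\mu\mathcal R.$$
Up to $O(a|\mathcal R||D^2u|)$, the first term of (3.5) is therefore
$$
\frac aN\Big[eyX^2+\frac baM^2-\frac ba\,\frac{a'\lambda\mu}a\,XM\Big].
$$
Now
$$\Big(\frac{a'\lambda\mu}a\Big)^2=(y-1)(e-y)\le(1-\sqrt e)^2y.$$
Also $(b/a)(1-\sqrt e)^2\le2e$, because $b/a\le2\min\{1,e\}$. So the square of the mixed coefficient is at most $2ey\,b/a$, which is half of the critical value. The bracket is thus bounded below by $c^{-1}N(P^2+R^2)$.

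Since $Q^2\lesssim P^2+R^2+\mathcal R^2$, the first inequality in (3.12) follows. The second follows from $\partial_iZ=g'X+O(\sigma a|Du||D^2u|)$ and $Y_i=yX-\lambda\mathcal R$. ∎

### 3.3. The weighted inequality

Let $\delta\in(0,1)$. If the ratio of the singular values is at least $\delta$, then $\delta N/2\le|d|\le N/2$. Hence (1.2) and (2.4) give
$$
\sigma\le\max\big\{\delta,\ c(p,\kappa,\delta)\,L\,(1+N)^{\kappa-p/2}\big\}. \tag{3.13}
$$
We fix $L_0(p,\kappa)>0$ so small that $\sigma\le\sigma_0$ everywhere whenever $L\le2L_0$. Until the end of Section 4 we assume that
$$
p\ge8/7\qquad\text{or}\qquad L\le2L_0 . \tag{3.14}
$$
Set $\mathcal W:=\mathcal V$ in the first case, and $\mathcal W:=\mathcal U$ otherwise. By Lemmas 3.2 and 3.3,
$$
\operatorname{div}\mathcal W\ge c^{-1}\mathcal G-c|f|^2/a\qquad\text{almost everywhere.} \tag{3.15}
$$

**Proposition 3.4.** *For every $\gamma\ge0$ and every smooth, compactly supported $\eta$,*
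$$
\int\eta^2Z^\gamma\mathcal G\le c(\gamma)\int Z^{\gamma+1}|\nabla\eta|^2+c(\gamma)\int\eta^2Z^\gamma\frac{|f|^2}a . \tag{3.16}
$$

*Proof.* We have
$$
\operatorname{div}(Z^\gamma\mathcal U)=Z^\gamma\Big[\operatorname{div}\mathcal U+\frac\gamma Z\Big(\frac gN\nabla Z\cdot Y+\psi\,\nabla Z\cdot J\Big)\Big].
$$
By (3.13), $\sigma\to0$ as $H\to\infty$. By (3.10), $|\psi\,\nabla Z\cdot J|\lesssim H^{2\kappa-p}Z\mathcal G$, and here $2\kappa<p$. Lemma 3.3 therefore provides $H_0(\gamma)$ such that
$$\operatorname{div}(Z^\gamma\mathcal U)\ge Z^\gamma\big(c^{-1}\mathcal G-c(\gamma)|f|^2/a\big)\qquad\text{on }\{H\ge H_0\}.$$
On $\{H\le H_0\}$, the bounds (3.3), (3.10) and (3.11) give $|\operatorname{div}(Z^\gamma\mathcal U)|\le c(\gamma)\mathcal G$.

By (3.15), if $\Gamma=\Gamma(\gamma)$ is large, the field $Z^\gamma\mathcal U+\Gamma\mathcal W$ has divergence at least $Z^\gamma(c^{-1}\mathcal G-c|f|^2/a)$ almost everywhere. By (3.10), its modulus is at most $cZ^{\gamma+1/2}\sqrt{\mathcal G}$. Multiply by $\eta^2$, integrate by parts and apply Young's inequality. ∎

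## 4. A priori gradient continuity

**Proposition 4.1.** *Assume (3.14). Let $u$ be a smooth solution of (3.1) in a ball $B$, with*
$$
\int_B\big[\phi(Du)+|f|^2\log^\alpha(e+|f|)\big]\le A,\qquad\alpha>2,
$$
*and let $B'\Subset B$ be a ball. Then $Du$ has a bound and a modulus of continuity on $B'$ that depend only on $(p,\kappa,L,\alpha,A,B',B)$. If in addition $\|f\|_{L^{d}(B)}\le A$ for some $d>2$, then the modulus is of Hölder type, with constants depending also on $d$.*

*Proof.* Constants may now depend on the listed quantities.

*Step 1: exponential integrability.* Let $\gamma\ge0$, $\omega:=Z^{(\gamma+1)/2}$ and $\eta:=\zeta^l$, where $\zeta$ is a cut-off function. Choose $l$ so large that $\omega^{2/l}\le Z^{1/2}$ and $\omega^{1/l}\le Z^{2-2/p_*}$. Put $I:=\|\nabla(\eta\omega)\|_{L^2}$. By (3.10), (3.16) and (2.5),
$$
I^2\le c\int(\eta\omega)^{2-2/l}Z^{1/2}+c\int|f|^2(\eta\omega)^{2-1/l}.
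$$
By the inequalities of Hölder and Sobolev, the first integral is at most $cI^{2-2/l}$. The second is at most
$$I^{2-1/l}\int|f|^2\big(1+(\eta\omega/I)^2\big).$$
This is bounded by $cI^{2-1/l}$, thanks to the inequality $xy\le x\log(e+x)+e^y$ and the Moser–Trudinger inequality [25].

Hence $I\le c$. Applying the Moser–Trudinger inequality once more, we get
$$
\int_{B''}\exp(H^\gamma)\le c(\gamma,B'')\qquad\text{for all }\gamma\ge0\text{ and }B''\Subset B. \tag{4.1}
$$

Let $\delta\in(0,1)$. Let $B_\varrho$ be a small ball centered in $B'$, and write $\ell:=\log(1/\varrho)$. We claim that
$$
\fint_{B_\varrho}H^K\le c\,\ell^\delta,\qquad\int_{B_\varrho}\frac{|f|^2}a\le c\int_{B_\varrho}|f|^2H\le c\,\ell^{\delta-\alpha}. \tag{4.2}
$$
The first bound follows from (4.1) and Jensen's inequality. For the second, split $B_\varrho$ into three parts.

* The set where $|f|\le\varrho^{-1/2}$ contributes at most $c\varrho\ell$.
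* The set where $|f|>\varrho^{-1/2}$ and $H\le\log^\delta|f|$ contributes at most $c\ell^{\delta-\alpha}$.
* On the rest, $|f|^2H\le\exp(3H^{1/\delta})$. By (4.1) and Hölder's inequality, this part contributes at most $c\varrho$.

*Step 2: hole filling.* Let $a_*:=(\varsigma+N)^{(p_*-2)/2}$ and $V:=V_{\varsigma,p_*}$. Then $a_*\lesssim a\lesssim H^Ka_*$, and (3.11) gives
$$
|\nabla V(Du)|\approx a_*^{1/2}|D^2u|\lesssim H^K\sqrt{\mathcal G}. \tag{4.3}
$$
Let $\mathcal A:=B_\varrho\setminus B_{\varrho/2}$, and choose $\xi_0$ such that $V(\xi_0)$ is the mean of $V(Du)$ over $\mathcal A$. Write $\mathcal W$ in the form (3.3), and subtract from it the divergence-free field $\sum E_{ij}(\xi_0)\nabla^\perp\partial_ju^i$. By (2.1), (3.3) and (4.3), the difference is bounded by
$$c(H+|\xi_0|)^K|V(Du)-V(\xi_0)|\sqrt{\mathcal G}.$$
Testing (3.15) with a cut-off function then gives
$$
\int_{B_{\varrho/2}}\mathcal G\le\frac c\varrho\int_{\mathcal A}(H+|\xi_0|)^K|V(Du)-V(\xi_0)|\sqrt{\mathcal G}+c\int_{B_\varrho}\frac{|f|^2}a .
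$$
Apply Hölder's inequality with exponents $(4,4,2)$, the Sobolev–Poincaré inequality from $W^{1,4/3}(\mathcal A)$ to $L^4(\mathcal A)$, and (4.3). After enlarging $K$, we obtain
$$
\int_{B_{\varrho/2}}\mathcal G\le c\Big(\fint_{B_\varrho}H^K\Big)\int_{B_\varrho\setminus B_{\varrho/2}}\mathcal G+c\int_{B_\varrho}\frac{|f|^2}a . \tag{4.4}
$$

*Step 3: iteration.* Let $G_j$ be the integral of $\mathcal G$ over the ball of radius $2^{-j}$. By (3.16) and Step 1, $G_j\le c$ for large $j$. By (4.2) and (4.4),
$$
(1+\Lambda_j)G_{j+1}\le\Lambda_jG_j+cj^{\delta-\alpha},\qquad\Lambda_j:=cj^\delta .
$$
For large $j$ we have $(1+\Lambda_j)(1+1/j)^{\delta-\alpha}\ge\Lambda_j+1/2$. Induction therefore gives $G_j\le cj^{\delta-\alpha}$.

By Poincaré's inequality, (4.2) and (4.3), the mean oscillation of $V(Du)$ on the ball of radius $2^{-j}$ is at most
$$cj^{\delta}G_j^{1/2}\le cj^{(3\delta-\alpha)/2}.$$
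This is summable if $3\delta<\alpha-2$. We obtain a modulus of continuity and a bound for $V(Du)$, and hence for $Du$.

If $f\in L^d$ with $d>2$, insert the bound for $Du$ in (4.4). The factor in front of the annulus integral becomes a constant, and the last term is at most $c\varrho^{2-4/d}$. So $G_j$ decays geometrically, and the modulus is of Hölder type. ∎

Hole filling with a slowly diverging constant, as in Step 3, goes back to Frehse & Seregin [15].

## 5. Excess decay and the regular set

We now fix $\varsigma,\varepsilon>0$, and allow constants to depend on them. The aim of this section is the following result.

**Proposition 5.1.** *Assume (1.2), with $p\ge8/7$ or $L\le L_0$. Let $B$ be a ball, let $\chi\in C^\infty(\bar B)$ satisfy $1/2\le\chi\le2$, and let $G(x,y)$ be smooth with $D_yG$ bounded. Then every minimizer of*
$$
\int_B\big[\chi(x)\phi(Dv)+h(\det Dv)+G(x,v)\big]dx \tag{5.1}
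$$
*in a Dirichlet class of $W^{1,r}(B,\mathbb R^2)$ is smooth in $B$.*

Such minimizers exist, by polyconvexity and because $r>2$. For $t\in[0,2]$, put
$$
W_t(\xi):=\phi(\xi)+t\,h(\det\xi),\qquad \Psi_A(\xi):=(1+|A|+|\xi|)^{r-2}|\xi|^2 .
$$
By (1.2) and the choice of $r$,
$$
\big|D^2W_t(\xi)-\varepsilon D^2|\xi|^r\big|=o(|\xi|^{r-2})\quad\text{as }|\xi|\to\infty,\text{ uniformly in }t. \tag{5.2}
$$
By (2.4) and Jensen's inequality, for all $A\in\mathbb R^{2\times2}$ and $\varphi\in W^{1,r}_0$,
$$
\int\big[W_t(A+D\varphi)-W_t(A)\big]\ge c^{-1}\int\Psi_A(D\varphi). \tag{5.3}
$$

Let $\mathcal T$ be the set of those $t\in[0,2]$ for which every local minimizer of $\int W_t(Dv)$, on any planar open set, is smooth. By Uhlenbeck's theory [29], we have $0\in\mathcal T$, and local minimizers of $\int|Dv|^r$ are of class $C^{1,\alpha_0}_{\rm loc}$ for some $\alpha_0\in(0,1)$. We shall prove that $\mathcal T=[0,2]$.

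We call $v$ *$(t,\omega)$-minimal* in $B_\varrho$ if, for all $\varphi\in W^{1,r}_0(B_\varrho,\mathbb R^2)$,
$$
\int_{B_\varrho}\big[W_t(Dv)-W_t(Dv+D\varphi)\big]\le\omega\int_{B_\varrho}(1+|Dv|+|D\varphi|)^{r-1}|D\varphi| .
$$
We define the excess by
$$\mathfrak F(v;\varrho):=\fint_{B_\varrho}\big|V_{1,r}(Dv)-(V_{1,r}(Dv))_{B_\varrho}\big|^2.$$

If $\omega$ is small, such maps satisfy Evans' Caccioppoli inequality [13], in the form uniform in $A$ (cf. [12]). For every affine map $\ell$ with gradient $A$, and every $y\le\varrho/2$,
$$
\mathfrak F(v;y)\le c\fint_{B_y}\Psi_A(Dv-A)\le c\fint_{B_{2y}}\Psi_A\Big(\frac{v-\ell}y\Big)+c\,\omega^2(1+|A|)^r. \tag{5.4}
$$
The usual proof uses only (5.3) and the bound $|D^2W_t|\le cH^{r-2}$. The additional term is at most
$$c\omega\big[\Psi_A(Dv-A)+\Psi_A(D\varphi)+(1+|A|)^{r-1}|D\varphi|\big],$$
and it is absorbed by Young's inequality and hole filling.

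**Lemma 5.2.** *For every $t_0\in\mathcal T$ there is $\delta\in(0,1/4)$ with the following property. Suppose that $|t-t_0|\le\delta$, that $v$ is $(t,\omega)$-minimal in $B_\varrho$, and that*
$$
\omega^2\fint_{B_\varrho}(1+|Dv|)^r<\delta\,\mathfrak F(v;\varrho).
$$
*Then $\mathfrak F(v;\vartheta\varrho)\le\vartheta^{\alpha_0}\mathfrak F(v;\varrho)$ for some $\vartheta\in[\delta,1/4]$.*

Note that the excess is not assumed to be small.

*Proof.* By scaling, we may take $\varrho=1$. Suppose that $v_i,t_i,\omega_i$ violate the statement with $\delta=1/i$. Put $\mathfrak F_i:=\mathfrak F(v_i;1)$. Choose $A_i$ such that $V_{1,r}(A_i)$ is the mean of $V_{1,r}(Dv_i)$, and let $\Lambda_i:=1+|A_i|$. Define $\tau_i>0$ by
$$(\Lambda_i+\tau_i)^{r-2}\tau_i^2=\mathfrak F_i.$$
Then $\fint_{B_1}(1+|Dv_i|)^r\approx(\Lambda_i+\tau_i)^r$, so that
$$\omega_i^2(\Lambda_i+\tau_i)^r=o(\mathfrak F_i),\qquad\omega_i\to0.$$

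Subtract constants so that $v_i$ has mean zero, and set $w_i:=(v_i-A_ix)/\tau_i$. By (2.1),
$$\int_{B_1}\Psi_{A_i}(\tau_iDw_i)\le c\,\mathfrak F_i.$$
We claim that, along a subsequence, $w_i\to w$ in $L^r(B_1)$ with $w\in C^{1,\alpha_0}_{\rm loc}$. There are two cases.

*Case 1: $\tau_i/\Lambda_i\to0$.* Then $w_i$ is bounded in $W^{1,2}$, and hence precompact in $L^r$. Almost minimality gives
$$\Big|\int DW_{t_i}(Dv_i)\cdot D\varphi\Big|\le c\,\omega_i\Lambda_i^{r-1}\|D\varphi\|_\infty.$$
Dividing by $\Lambda_i^{r-2}\tau_i$, we get $\int\mathbb A_iDw_i\cdot D\varphi\to0$, where
$$
\mathbb A_i:=\Lambda_i^{2-r}\int_0^1D^2W_{t_i}(A_i+y\tau_iDw_i)\,dy .
$$
By (5.2), a subsequence of $\mathbb A_i$ converges in measure to a constant $\mathbb A$. By (5.3), $\mathbb A$ is Legendre–Hadamard elliptic.

The fields $\mathbb A_iDw_i$ are equi-integrable, because $|\mathbb A_i||Dw_i|^2\le c\,\Psi_{A_i}(\tau_iDw_i)/\mathfrak F_i$ and $|\mathbb A_i|\le c(1+|Dw_i|)^{r-2}$. Hence $\operatorname{div}(\mathbb ADw)=0$, and $w$ is smooth.

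*Case 2: $\tau_i\ge c^{-1}\Lambda_i$.* Then $v_i/\tau_i$ is bounded in $W^{1,r}$. By (5.2), along a subsequence,
$$\big|\tau_i^{-r}W_{t_i}(\tau_i\xi)-W^\infty(\xi)\big|\le o(1)(1+|\xi|^r).$$
Here $W^\infty$ is $\varepsilon|\xi|^r$ if $\tau_i\to\infty$, and it is a rescaling of $W_{t_0}$ otherwise.

So the maps $v_i/\tau_i$ minimize $\int W^\infty$ up to errors tending to zero. The integrand $W^\infty$ is nonnegative and polyconvex, with $r$-growth. By lower semicontinuity and the standard cut-off argument, the weak limit is a local minimizer of $\int W^\infty$. It is therefore of class $C^{1,\alpha_0}_{\rm loc}$, by [29] or because $t_0\in\mathcal T$. This limit differs from $w$ by a linear map, and the claim follows.

Now apply (5.4) to $v_i$ with $\ell(x):=A_ix+\tau_i\big(w(0)+Dw(0)x\big)$. For each fixed $\vartheta\le1/4$ we obtain
$$
\limsup_{i\to\infty}\frac{\mathfrak F(v_i;\vartheta)}{\mathfrak F_i}\le c(w)\,\vartheta^{2\alpha_0}.
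$$
For small $\vartheta$, this contradicts the choice of $v_i$. ∎

**Lemma 5.3.** *Let $v$ minimize (5.1) with $h$ replaced by $th$. Suppose that $t/\chi(x_0)\in[0,2]$ is at distance less than $\delta$ from some $t_0\in\mathcal T$, where $\delta$ is given by Lemma 5.2, and that $t/\chi\le2$ near $x_0$. Then $v$ is smooth near $x_0$.*

*Proof.* Freezing $\chi$ and using Poincaré's inequality for the term $G$, we see that $v$ is $(t/\chi(x),c\varrho)$-minimal in small balls $B_\varrho(x)$ near $x_0$.

The map $v$ is also a quasiminimizer of $\int(1+|Dv|^r)$, so $Dv$ is locally integrable to a power larger than $r$ [17, Chapter 6]. Thus
$$\varrho^2\fint_{B_\varrho(x)}(1+|Dv|)^r\le c\varrho^\beta\qquad\text{for some }\beta\in(0,\alpha_0].$$
At each radius, either Lemma 5.2 applies, or $\mathfrak F(v;\varrho/4)\le16\,\mathfrak F(v;\varrho)\le c\varrho^\beta$.

Iterating, we get $\mathfrak F(v;\varrho)\le c\varrho^\beta$, uniformly for $x$ near $x_0$. So $Dv$ is Hölder continuous near $x_0$, and Schauder theory for strongly elliptic systems shows that $v$ is smooth there. ∎

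*Proof of Proposition 5.1.* Lemma 5.3, with $\chi=1$ and $G=0$, shows that $\mathcal T$ is open in $[0,2]$.

To see that $\mathcal T$ is closed, let $t_i\in\mathcal T$ converge to $t$, and let $v$ minimize $\int W_t$ in a ball $B$. Put
$$\Theta(y):=\sqrt{1+|y|^2}-1,$$
and choose smooth maps $\tilde v_i\to v$ in $L^1(B)$. Let $v_i$ minimize
$$
\int_B\big[W_{t_i}(Dw)+\Theta(w-\tilde v_i)\big]\qquad\text{over }w\in v+W^{1,r}_0(B,\mathbb R^2).
$$
Compare $v_i$ with $v$. By lower semicontinuity, every weak limit $\bar v$ of $v_i$ satisfies
$$\int_B\big[W_t(D\bar v)+\Theta(\bar v-v)\big]\le\int_BW_t(Dv).$$
Since $v$ is a minimizer, $\bar v=v$.

By Lemma 5.3, each $v_i$ is smooth. It solves (3.1) with $t_ih$ in place of $h$, and with $|f|\le1$. Since (3.14) holds for $t_ih$, Proposition 4.1 gives local $C^{1,\beta}$ bounds that do not depend on $i$. Hence $v\in C^{1,\beta}_{\rm loc}$, and $v$ is smooth by Schauder theory. So $t\in\mathcal T$.

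We conclude that $\mathcal T=[0,2]$. Lemma 5.3 with $t=1$ completes the proof. ∎

## 6. Borderline gradient continuity and absence of cavitation

Let $U$ and $u_j$ be as in Lemma 2.1.

### 6.1. Proof of Theorem 1

Fix a ball $B\Subset U$, and let $f_j$ be mollifications of $f$. They converge to $f$ in $L^2$, and they satisfy the integrability assumptions on $f$ uniformly.

Choose approximating integrands $\phi^j$ as in Section 2.2, with $\varepsilon_j\to0$, and with $\varsigma_j\to0$ if $p<2$. Since $u_j$ is smooth on $\bar B$, we can require that $\varepsilon_j\int_B\phi_2(Du_j)\to0$. Let $v_j$ minimize
$$
\int_B\big[\phi^j(Dv)+h(\det Dv)-f_j\cdot v+\Theta(v-u_j)\big]\qquad\text{over }v\in u_j+W^{1,r}_0(B,\mathbb R^2).
$$
Comparison with $u_j$ bounds $\int_B\phi^j(Dv_j)$. Together with (2.2), it also gives
$$
\mathcal F(v_j;B)+\int_B\Theta(v_j-u_j)\le\mathcal F(u_j;B)+o(1).
$$
By Lemma 2.1, $\int_B\Theta(v_j-u_j)\to0$. Hence $v_j\to u$ in $L^1(B)$.

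By Proposition 5.1, $v_j$ is smooth. It solves (3.1) with right-hand side $f_j-D\Theta(v_j-u_j)$. By Proposition 4.1, the gradients $Dv_j$ are locally bounded and equicontinuous in $B$, with uniform local Hölder bounds if $f\in L^d$, $d>2$.

Thus $v_j\to u$ in $C^1_{\rm loc}(B)$. This proves the regularity statements, and the Euler–Lagrange system passes to the limit.

It remains to compare the two energies on a ball $U'\Subset\Omega$. The constant sequence gives $\bar{\mathcal F}(u;U')\le\mathcal F(u;U')$. The converse inequality is the lower semicontinuity of nonnegative planar polyconvex integrals along $W^{1,2}$ sequences converging weakly in $W^{1,p}$, $p>1$; see [8]. ∎

### 6.2. Proof of Theorem 2

*Step 1: a comparison functional.* Choose $\Lambda\ge1$ with $\Lambda^{p/2-1}L\le L_0$. This is possible because $p<2$.

The map $\Lambda^{1/2}u$ is a local minimizer of the extension of (1.1), with $f$ multiplied by a constant and with $h$ replaced by
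$$h_1(t):=\Lambda^{p/2}h(t/\Lambda).$$
We work with this map, and keep the notation $u$, $u_j$, $f$. Put $h_2:=\Lambda^{p/2-1}h$, which satisfies (1.2) with constant $L_0$. Since $\frac{d}{d\Lambda}[\Lambda h(t/\Lambda)]=h(0)-\psi(t/\Lambda)$, we have
$$
|h_1(\det\xi)-h_2(\det\xi)|\le cH^{2\kappa},\qquad\text{where }2\kappa<p. \tag{6.1}
$$
In this proof, constants may also depend on $h(0)$ and $m$.

*Step 2: an estimate for comparison maps.* Take $\varsigma=1$. Let $\chi$ be smooth, with $1/2\le\chi\le2$ and $|\nabla\chi|\le1$. Let $v$ minimize $\int_{B_1}[\chi\phi(Dv)+h_2(\det Dv)]$ for its own boundary values. We claim that, for $\delta\in(0,1)$ and $\vartheta\le1/4$,
$$
\int_{B_{2\vartheta}}\phi(Dv)\le c_\delta\,\vartheta^{2-\delta}\int_{B_1}\big(1+\phi(Dv)\big), \tag{6.2}
$$
with $c_\delta$ independent of $\varepsilon$ and $\chi$.

By Proposition 5.1, $v$ is smooth. At each point it satisfies (3.4) with $k=h_2''(d)/\chi$, and with right-hand side $\tilde f:=a\,Dv\,\nabla\log\chi$. Note that $|\tilde f|^2/a\lesssim g$.

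Define $\mathcal U$ and $Z$ with $\psi$ equal to $\chi^{-1}\int_0^dyh_2''(y)\,dy$. The only change in Section 3 is that $\nabla\psi$ acquires a term $O(\psi)$. This adds $O(|\psi J|)=O(\sqrt{Z\mathcal G})$ to $\operatorname{div}\mathcal U$, and $O(Z)$ to $\nabla Z$. Since $h_2/\chi$ has constant at most $2L_0$, Lemma 3.3 applies everywhere. Together with (3.10), it gives
$$
\operatorname{div}\mathcal U\ge c^{-1}\mathcal G-cZ,\qquad|\mathcal U|^2\lesssim Z\mathcal G,\qquad|\nabla\sqrt Z|^2\lesssim\mathcal G+Z .
$$
Testing with a cut-off function, we get $\|\sqrt Z\|^2_{W^{1,2}(B_{1/2})}\le c\int_{B_1}Z$. The claim follows from the embedding of $W^{1,2}$ into $L^{4/\delta}$ and Hölder's inequality.

*Step 3: transfer to $u$.* Let $B_\varrho(x)\Subset U$. Rescale it to $B_1$, keeping gradients unchanged. The rescaled datum $f$ has $L^m$ norm comparable to
$$\mathfrak S(\varrho):=\Big(\varrho^m\fint_{B_\varrho(x)}|f|^m\Big)^{1/m}.$$

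Take $\vartheta$ so small that $\lambda_0:=2c_\delta\vartheta^{2-\delta}\le1$. Let $\zeta$ be a cut-off function with $\zeta=1$ on $\bar B_\vartheta$, with support in $B_{2\vartheta}$, and with $|\nabla\zeta|\le2/\vartheta$. Put
$$
\chi:=1+\frac\vartheta4(\lambda_0-\zeta).
$$
Choose $\phi=\phi^j$ with $\varepsilon_j\int_{B_1}\phi_2(Du_j)\le1$. Let $v_j$ be as in Step 2, with the boundary values of $u_j$. Then
$$
\int_{B_1}\big[\chi\phi(Dv_j)+h_2(\det Dv_j)\big]\le\int_{B_1}\big[\chi\phi(Du_j)+h_2(\det Du_j)\big].
$$

On the other hand, Lemma 2.1 gives $\mathcal F(u_j;B_1)\le\mathcal F(v_j;B_1)+1$ for large $j$. We combine this with (2.2), (6.1), and the inequalities of Sobolev and Young. For any $\eta>0$, we obtain
$$
\int_{B_1}\big[\phi(Du_j)+h_2(\det Du_j)\big]\le\int_{B_1}\big[\phi(Dv_j)+h_2(\det Dv_j)\big]+\eta\int_{B_1}\big[\phi(Du_j)+\phi(Dv_j)\big]+c_\eta\big(1+\mathfrak S^{p'}\big).
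$$
When we add the last two inequalities, the determinant terms cancel. With $\eta:=\vartheta\lambda_0/8$, what remains is
$$
\int_{B_1}\Big(\zeta-\frac{3\lambda_0}2\Big)\phi(Du_j)\le\int_{B_1}\Big(\zeta-\frac{\lambda_0}2\Big)\phi(Dv_j)+c_\vartheta\big(1+\mathfrak S^{p'}\big).
$$
By (6.2), the integral on the right is at most a constant. Using (2.2) again, we arrive at
$$
\int_{B_\vartheta}|Du_j|^p\le\int_{B_1}\zeta|Du_j|^p\le c\lambda_0\int_{B_1}|Du_j|^p+c_\vartheta\big(1+\mathfrak S^{p'}\big). \tag{6.3}
$$

*Step 4: iteration.* Let $\nu$ be a weak* limit of the measures $|Du_j|^p\,dx$, so that $\nu\ge|Du|^p\,dx$. Put
$$\mathfrak O(\varrho):=\varrho\big(\varrho^{-2}\nu(\bar B_\varrho(x))\big)^{1/p}.$$
By Poincaré's inequality, $\mathfrak O(\varrho)$ controls the mean oscillation of $u$ on $B_\varrho(x)$.

Fix $\beta\in(0,1)$. Choose $\delta<p(1-\beta)$, and then $\vartheta$ small. Letting $j\to\infty$ in (6.3) and scaling back, we get
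$$
\mathfrak O(\vartheta\varrho)\le\tfrac12\vartheta^\beta\,\mathfrak O(\varrho)+c\varrho+c\Big(\varrho^{pm}\fint_{B_\varrho(x)}|f|^m\Big)^{\frac1{m(p-1)}}. \tag{6.4}
$$
The last term is at most $c\,\mathbf W^f_m(x,2\varrho)$. Hence $\mathfrak O(\varrho)\to0$ locally uniformly in $x$. Summing (6.4) over the radii $\vartheta^i\varrho$ gives
$$
\sum_{i\ge0}\mathfrak O(\vartheta^i\varrho)\le c\,\mathfrak O(\varrho)+c\varrho+c\,\mathbf W^f_m(x,2\varrho).
$$
So the averages $(u)_{B_\varrho(x)}$ converge locally uniformly as $\varrho\to0$, and $u$ is continuous.

For the remaining assertions, take $m=2p/(3p-2)$, which is less than $2/p$. If $f\in L(2/p,1/(p-1))$, then Hardy's inequality shows that $\mathbf W^f_m(x,\varrho)\to0$ uniformly in $x$. If $f\in L^2$, then the last term in (6.4) is at most $c\varrho$. In that case $\mathfrak O(\varrho)\le c\varrho^\beta$, and so $u\in C^{0,\beta}_{\rm loc}$. ∎
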